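# The light cone of the Bose–Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** For interacting bosons on $\mathbb Z^d$ started at bounded density, the best known Lieb–Robinson light cone has radius about $t^d$. This is optimal if the interactions may be arbitrarily strong or cubic in the density. For the Bose–Hubbard model itself, the exponent was only known to lie between $1$ and $d$. We prove that for bounded, time-dependent two-body couplings the optimal radius is $t^{(d+1)/2}$, up to logarithms. For the time-independent Bose–Hubbard model we prove the bound $t^{3/2+\varepsilon}$ in every dimension. This answers a question of Kuwahara and Lemm for the standard model. We also determine the limit of the optimal exponent for two-body power-law couplings as the decay exponent tends to infinity.

## 1. Setting and results

Let $\Lambda\subset\mathbb Z^d$ be finite, with the supremum distance. Write $X[R]$ for the $R$-neighbourhood of $X$, $B_r(x)=\{x\}[r]$, $n_x=b_x^*b_x$ and $n_X=\sum_{x\in X}n_x$. We consider

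$$
H(s)=\sum_{x,y}J_{xy}(s)b_x^*b_y+\frac12\sum_{x,y}V_{xy}(s)n_xn_y,\qquad \sum_y|J_{xy}|\le1,\quad\sum_y|V_{xy}|\le1. \tag{1}
$$

Here $J$ is Hermitian, $V$ is real symmetric, and both are piecewise continuous in time. The Hamiltonian has *range* $a$ if $J_{xy}=V_{xy}=0$ for $|x-y|>a$. After rescaling time, (1) includes the standard and extended Bose–Hubbard models with any fixed parameters.

Let $U(t,s)$ be the evolution from time $s$ to time $t$, and put $\tau_t(A)=U(0,t)AU(t,0)$. Let $H_Y$ consist of the terms supported in $Y$, and let $\tau^Y_t$ be its dynamics.

The initial state has *bounded density*:

$$
\sup_x\operatorname{Tr}\big(\rho\,e^{n_x/\lambda}\big)\le2. \tag{2}
$$

Examples are Mott states and products of coherent states. As in [1, 4, 5], the observable $A$ is supported on a set $X$, has norm at most one, and changes $n_X$ by at most $q_0$. We estimate the Hilbert–Schmidt norm

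$$
\mathcal E(t,R)=\big\|\big(\tau_t(A)-\tau_t^{X[R]}(A)\big)\rho^{1/2}\big\|_2 ,
$$

which dominates the trace-norm error $\|(\tau_t(A)-\tau_t^{X[R]}(A))\rho\|_1$.

The constants $c,C>0$ in the theorems may depend on $d,\lambda,q_0,\operatorname{diam}X$ and the fixed parameters of each statement. They never depend on $\Lambda$, the total particle number, $t$ or $R$.

### Previous results

- Kuwahara, Vu and Saito [1] proved the cone $t^d\operatorname{polylog}t$ for arbitrary finite-range functions of the occupation numbers. They attained it with a protocol whose interaction coefficients are unbounded. Elgart and Lemm [2] recently gave a shorter proof of the upper bound. See [3] for a review.
- Rubiliani, Shang and Kuwahara [4] attained the exponent $d$ with bounded coefficients, using cubic density terms. For two-body couplings decaying like $|x-y|^{-\alpha}$ with $\alpha\ge2d+1$, their lower and upper exponents are $1$ and $d+2$. They raise the problem of recovering the short-range limit.
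- Kuwahara and Lemm [5] treated time-independent, translation-invariant systems with on-site repulsion $n^p$, $p>d+1$. For expectation values they obtained the velocity $t^{d/(p-d-1)}$, which improves on [1] in $d=2,3$ only for $p\ge6$. Their Question 1′ asks whether the velocity $t^{d-1}$ can be improved. For the standard model in $d\le3$, they write that this "is not clear at all, even at a physical level".
- Linear or almost linear cones are known for special states, such as stationary states or states with an empty region [8–11].
- Wang and Hazzard [7] obtained a velocity of order $\sqrt N$ for the model truncated at $N$ bosons per site.

### New results

**Theorem 1 (upper bound).** *Let $H$ be of the form (1), with finite range. For $t\ge1$ and $u\ge C\log(2t)$,*

$$
\mathcal E(t,R)\le Ce^{-cu}\qquad\text{whenever}\qquad R\ge C\,t\,u\,(t+u)^{(d-1)/2}.
$$

In particular, a radius of order $t^{(d+1)/2}\log t$ gives any prescribed inverse-polynomial accuracy.

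**Theorem 2 (optimality).** *Let $d\ge2$ and let $t$ be large. There exist*

- *a box $\Lambda$ and a Hamiltonian (1) with nearest-neighbour hopping and on-site interaction only,*
- *product coherent states $\psi_\pm$ with mean occupation one, which agree outside the hyperplane $x_1=0$,*
- *an observable $A$ of norm one that is a function of $n_{Re_1}$, where $R\ge c\,t^{(d+1)/2}/\sqrt{\log t}$,*

*such that $\pm\langle\psi_\pm,\tau_t(A)\psi_\pm\rangle\ge1-1/t$.*

Both states satisfy (2) with $\lambda=2$, and they agree within distance $R-1$ of $A$. Hence $\mathcal E(t,R-1)\ge1-1/t$ for one of them. The optimal exponent for finite-range Hamiltonians (1) is therefore exactly $(d+1)/2$. For $d=1$, free bosons already attain it.

Without driving, the exponent is bounded independently of the dimension.

**Theorem 3 (time-independent models).** *Let*

$$
H=\sum_{x,y}J_{xy}b_x^*b_y+\sum_xP(n_x), \tag{3}
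$$

*where $J$ is as in (1), time-independent and of finite range, and $P$ is a real polynomial of degree $p\ge2$. For all $\varepsilon,M>0$ and $t\ge1$:*

*(a) The probability that $n_x>t^{1/(p-1)+\varepsilon}$ at time $t$ is at most $Ct^{-M}$.*

*(b) With $\beta=1+1/\max(2,p-1)$, we have $\mathcal E(t,R)\le CR^{-M}$ whenever $R\ge t^{\beta+\varepsilon}$.*

For the standard Bose–Hubbard model, repulsive or attractive, occupations are thus at most $t^{1+\varepsilon}$ and the cone is at most $t^{3/2+\varepsilon}$. The previous general bound on occupations was about $t^d$ [1]. For translation-invariant systems, $\langle n_x^2\rangle\lesssim t^d$ was shown in [6]. Theorem 3 needs no translation invariance. It does assume (2), whereas [5] assumes only bounded energy density.

**Theorem 4 (power laws).** *Let $0<\varepsilon\le1$ and $\alpha\ge d+6d^2(d+2)/\varepsilon$. Let $H$ be of the form (1) with $|J_{xy}|+|V_{xy}|\le C_0(1+|x-y|)^{-\alpha}$. Then $\mathcal E(t,R)\le C/t$ for $t\ge 1$ and $R\ge Ct^{(d+1)/2+\varepsilon}$.*

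Together with Theorem 2, this shows that the optimal two-body exponent is $(d+1)/2+O(1/\alpha)$ as $\alpha\to\infty$.

### Idea of the proof

At time $t$, a ball of radius $t$ holds about $t^d$ bosons, so a typical shell in it holds $t^{d-1}$. With bounded two-body couplings, the speed at occupation $n$ should be the Bogoliubov sound speed $\sqrt n$. This predicts the velocity $t^{(d-1)/2}$. The difficulty is to obtain the square root while charging only the *average* shell occupation, although the bosons move and may be in a superposition of very uneven configurations.

We expand the equations of motion for commutators with $b_x,b_x^*,n_x$. Each step produces at most one ladder operator, which gives the square root, in the spirit of [7]. Every $\log N$ steps we delete the shells just crossed. This forces the expansion to advance and is related to the path expansions of [12, 2]. A moving exponential weight then shows that the expansion meets each boson essentially once.

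## 2. Particle transport

All computations may be made on vectors with bounded particle number and then extended by continuity or monotone convergence. We regard $\rho^{1/2}$ as a unit vector in the Hilbert–Schmidt space.

By a *propagator* we mean a forward or backward evolution generated by the hopping term, possibly with some bonds deleted, plus any real function of the occupation numbers. Write $n(w)=\sum_xw_xn_x$. The next lemma is an exponential form of the weighted-number estimates in [2, 4].

**Lemma 5.** *Let $G$ be a propagator of duration $\sigma$. Suppose that the weights $w_x\in[0,1]$, as functions of elapsed time, satisfy*

$$
\dot w_x+2\sum_y|J_{xy}|\,|w_x-w_y|\le0 .
$$

*Then $\|e^{n(w(\sigma))}Ge^{-n(w(0))}\|\le1$.*

*Proof.* Let $\psi$ be an evolving vector and $\varphi=e^{n(w)}\psi$. Conjugation by $e^{n(w)}$ multiplies $b_x^*b_y$ by $e^{w_x-w_y}$ and fixes functions of the occupations. The anti-Hermitian part of the conjugated Hamiltonian is therefore $\sum J_{xy}\sinh(w_x-w_y)b_x^*b_y$. Hence

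$$
\frac12\frac{d}{ds}\|\varphi\|^2\le\sum_x\dot w_x\|b_x\varphi\|^2+\sum_{x,y}2|J_{xy}||w_x-w_y|\,\frac{\|b_x\varphi\|^2+\|b_y\varphi\|^2}{2}\le0.\qquad\square
$$

In all four theorems, $\sum_y|J_{xy}||x-y|^{d+1}$ is uniformly bounded. Constants may depend on this bound. For $r\ge1$ define

$$
\mathcal N_x=\sum_y\omega_yn_y,\qquad\omega_y=(1+|x-y|/r)^{-d-1},\qquad\text{so that }\sum_y\omega_y\le Cr^d .
$$

**Corollary 6.** *Let $G$ be a product of propagators of total duration at most $2r$ and at most one factor $A$. For $0\le\theta\le1$,*

$$
\|e^{c\theta\mathcal N_x}Ge^{-\theta\mathcal N_x}\|\le C,\qquad\|e^{cr^{-d}\mathcal N_x}G\rho^{1/2}\|_2\le C. \tag{4}
$$

*Proof.* Since $\omega_z/\omega_y\le(1+|y-z|/r)^{d+1}$, we have $|\omega_y-\omega_z|\le C\omega_y|y-z|^{d+1}/r$. So Lemma 5 applies to $w_y=\theta e^{-Cs/r}\omega_y$.

For the factor $A$, let $\mathcal N'$ be $\mathcal N_x$ with all weights on $X$ replaced by their minimum. Then $c\mathcal N_x\le\mathcal N'\le\mathcal N_x$. Write $A=\sum_{|j|\le q_0}A_j$, where $A_j$ changes $n_X$ by exactly $j$ and $\|A_j\|\le1$. Conjugation by $e^{\theta\mathcal N'}$ multiplies $A_j$ by a scalar of size at most $e^{q_0}$. This proves the first bound.

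By convexity and (2), $\operatorname{Tr}(\rho e^{2\theta\mathcal N_x})\le2$ if $2\theta\lambda\sum_y\omega_y\le1$. This gives the second bound. $\square$

## 3. A light cone for $N$ bosons in $\ell$ shells

In this section the system is a finite set $\Omega$. We write $\|O\|_N$ for the norm of $O$ on vectors with at most $N$ particles. Every Hamiltonian of the form (1) satisfies $\|H\|_N\le2N^2$.

**Lemma 7 (sweep estimate).** *Let $z:\Omega\to\mathbb R$ change by at most one across each hopping bond. Let $L\ge1$, $N\ge3$ and $1\le\ell\le N$. Consider a product*

$$
o_kG_k\cdots o_2G_2\,o_1G_1 ,
$$

*where the $G_i$ are propagators of total duration at most $s$. Each $o_i$ is either the identity or an annihilation operator $b_x$ with $i-L\le z(x)\le i$. Let $k'$ be the number of these annihilation operators.*

*Form $\mathcal S$ by inserting $m\le N$ extra factors of the form $b_y$, $b_y^*$ or $n_y$ anywhere between the given factors. Then*

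$$
\|\mathcal S\|_N\le e^{\ell}(4N)^m(2N)^{6s}\,(11LN/\ell)^{k'/2}.
$$

*Proof.* The particle number never exceeds $2N$. Put $\theta=\ell/N$ and $\phi(\xi)=(1+e^{-\xi})^{-1}$. We use the weights

$$
w_x=\theta\,\phi\big((z(x)-\gamma)/L\big),
$$

where the front $\gamma$ moves as follows. It starts at $0$ and drifts upward at speed $6$ during each $G_i$. If $\gamma\le i-\frac12$ when we reach $o_i$, we call $i$ *punctual* and let $\gamma$ jump to $i$. Otherwise we call $i$ *late*, and there is no jump.

If $i$ is late, the front has already crossed $[i-1,i-\frac12]$. All earlier jumps end at or below $i-1$, so it crossed this interval by drifting. The total drift is at most $6s$. Hence at most $12s$ indices are late.

We apply the factors one at a time to a unit vector $\psi$ and follow $\|e^{n(w)}\psi\|$. Initially this is at most $e^{\theta N}=e^\ell$.

* **Propagators.** Since $|\phi''|\le\phi'$, across a bond we have $|w_x-w_y|\le e\theta L^{-1}\phi'((z(x)-\gamma)/L)$. As $2e<6$, Lemma 5 shows that the norm does not increase.
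* **Jumps.** A jump decreases every weight, so it does not increase the norm.
* **Punctual $o_i=b_x$.** The jump covers $[i-\frac12,i]$, and $\phi'\ge0.19$ on $[-1,\frac12]$. So $w_x$ decreases by at least $\theta/(11L)$. Together, the jump and $b_x$ multiply the norm by at most
$$\sup_{n\ge0}\sqrt n\,e^{-n\theta/(11L)}\le(11L/\theta)^{1/2}.$$
* **Other factors.** A late $b_x$ costs at most $\sqrt{2N}$. An extra factor costs at most $4N$, because $0\le w\le1$.

At the end, the weighted norm dominates the unweighted one. $\square$

Now let $h:\Omega\to\mathbb Z$ be a *height function*, meaning that $|h(x)-h(y)|\le1$ whenever $x$ and $y$ are coupled. Let $H_j$ be the restriction of $H$ to $\{h\le j\}$, with evolution $U_j$. Let $O$ be supported in $\{h\le0\}$ and conserve the particle number. For $j\ge0$ put

$$
O_j(s)=U_j(s,0)\,O\,U_j(0,s),\qquad K_j(s)=[H_{j+1}(s)-H_j(s),\,O_j(s)] .
$$

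Note that $K_j=[H_{j'}-H_j,O_j]$ for every $j'>j$.

**Proposition 8.** *Let $H$ be of the form (1). Let $N,\ell$ be integers with $N\ge\max(|\Omega|,\ell,3)$ and $\ell\ge C\log N$, and put*

$$
v=\log N+\sqrt{(N/\ell)\log N}. \tag{5}
$$

*Then $\|K_\ell(s)\|_N\le e^{-2\ell}\|O\|_{2N}$ for $|s|\le c\ell/v$. For Hamiltonians of the form (3), the same holds with $v=N$. The constants are absolute.*

*Proof.* By time reversal we may assume $s\ge0$. Put $L=\lceil\log N\rceil\ge2$.

**Equations of motion.** Fix $j$. For $h(x)\le j$ let

$$
D_x^-=[b_x,O_j],\qquad D_x^+=[b_x^*,O_j],\qquad D_x^0=[n_x,O_j].
$$

With all sums restricted to $\{h\le j\}$, we have

$$
[b_x,H_j]=\sum_yJ_{xy}b_y+\Phi_xb_x,\qquad\Phi_x=\sum_yV_{xy}n_y+\tfrac12V_{xx}.
$$

For any time-independent $Q$, the Jacobi identity gives $i\partial_s[Q,O_j]=[H_j,[Q,O_j]]+[[Q,H_j],O_j]$. Therefore

$$
\begin{aligned}
i\dot D_x^-&=(H_j+\Phi_x)D_x^--D_x^-H_j+\sum_y\big(J_{xy}D_y^-+V_{xy}D_y^0b_x\big),\\
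i\dot D_x^+&=H_jD_x^+-D_x^+(H_j+\Phi_x)-\sum_y\big(J_{yx}D_y^++V_{xy}b_x^*D_y^0\big),\\
i\dot D_x^0&=H_jD_x^0-D_x^0H_j+\sum_yJ_{xy}\big(b_x^*D_y^-+D_x^+b_y\big)-\sum_yJ_{yx}\big(b_y^*D_x^-+D_y^+b_x\big).
\end{aligned}\tag{6}
$$

In each line, the first two terms generate left and right multiplication by propagators. Every other term contains one $D$ and at most one ladder operator. That operator is either an annihilator on the right or a creator on the left. The absolute values of the coefficients of these terms sum to at most $4$.

**One round.** For $j\ge L$ we express $K_j$ in terms of $K_{j-L}$ in three stages.

*(i) Opening.* We have

$$
K_j=\sum_{h(y)=j,\ h(x)=j+1}\big(J_{xy}b_x^*D_y^-+J_{yx}D_y^+b_x+V_{xy}D_y^0n_x\big).
$$

The coefficients have total absolute value at most $3N$. We count the factor at $x$ as extra.

*(ii) Ordinary steps.* At sites of positive height, all the $D$'s vanish at time zero. We apply Duhamel's formula for (6) a total of $L-1$ times. Each step adds one time integral, one propagator on each side, and at most one ladder operator. It lowers the height of the site of $D$ by at most one, so no initial terms appear.

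*(iii) Closing step.* We have reached $[Q,O_j(s')]$, where $Q\in\{b_x,b_x^*,n_x\}$ and $h(x)>j-L$. This $Q$ commutes with $O_{j-L}$. Duhamel's formula for $O_j-O_{j-L}$ gives

$$
[Q,O_j(s')]=-i\int_0^{s'}\big[Q,\;U_j(s',u)K_{j-L}(u)U_j(u,s')\big]\,du .
$$

We expand the commutator into its two terms and count $Q$ as extra.

A round thus has $L$ steps and produces two extra factors.

**Iteration.** Start from $K_\ell(s)$ and perform $m=\lfloor\ell/L\rfloor$ rounds. The number of steps is $k=mL\ge\ell/2$. The result is an exact integral over $s\ge s_1\ge\dots\ge s_k\ge0$ of a linear combination of terms

$$
(\mathcal S')^*\,K_{\ell-k}(s_k)\,\mathcal S .
$$

At fixed times, the coefficients have total absolute value at most $4^k(6N)^m$.

Both $\mathcal S$ and $\mathcal S'$ have the form in Lemma 7, with $z=\ell-h$. Indeed, ordinary step $i'$ of the round starting at level $j$ has overall index $i=\ell-j+i'$. It involves only heights in $[j-i',j]$, and there $z\in[i-L,i]$.

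Together, $\mathcal S$ and $\mathcal S'$ contain at most $k$ nontrivial factors $o_i$ and $2m\le N$ extra factors. Also $\|K_{\ell-k}\|_{2N}\le16N^2\|O\|_{2N}$. Since $K_\ell$ conserves the particle number, it suffices to take matrix elements between vectors with at most $N$ particles. Lemma 7 gives

$$
\|K_\ell(s)\|_N\le\frac{(4s)^k}{k!}\,(6N)^m\,e^{2\ell}(4N)^{2m}(2N)^{12s}\Big(\frac{11LN}{\ell}\Big)^{k/2}16N^2\|O\|_{2N}.
$$

We have $N\le N^m\le e^k$ and $\ell\le2k$. Moreover $(2N)^{12s}\le e^\ell$, because $s\le c\ell/\log N$. Using $k!\ge(k/e)^k$, we obtain

$$
\|K_\ell(s)\|_N\le\Big(\frac{Cs}{\ell}\sqrt{\frac{LN}{\ell}}\Big)^k\|O\|_{2N}.
$$

For small $c$, the bracket is at most $e^{-4}$. This proves the first claim.

**Hamiltonians (3).** Truncate every site at $N$ bosons, and replace $O$ by $O\,\mathbf 1[n_{\{h\le0\}}\le N]$. This does not change $K_\ell$ on vectors with at most $N$ particles. The hopping terms at each site now have total norm at most $2N$, and those joining heights $\ell$ and $\ell+1$ have total norm at most $2N^2$. The standard Lieb–Robinson iteration, which allows arbitrary on-site terms [15], yields

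$$
\|K_\ell(s)\|_N\le CN^3\|O\|_N\sum_{k\ge\ell}\frac{(CNs)^k}{k!}.
$$

This is at most $e^{-2\ell}\|O\|_N$ for $s\le c\ell/N$ and $\ell\ge C\log N$. $\square$

## 4. From local to global bounds

We now concatenate short time steps, following the strategy of [9, 1]. The cutting construction goes back to [13]. Define the set of vectors

$$
\mathcal T=\big\{U(s,0)\rho^{1/2},\ \ U(s,t)AU(t,0)\rho^{1/2}\ :\ 0\le s\le t\big\}.
$$

For $U=U(t,0)$ and any unitary $\tilde U$,

$$
U^*AU-\tilde U^*A\tilde U=\tilde U^*A\,(U-\tilde U)-\tilde U^*(U-\tilde U)\,U^*AU. \tag{7}
$$

So it suffices to approximate $U$ on the two vectors $\rho^{1/2}$ and $U^*AU\rho^{1/2}$. Their trajectories form $\mathcal T$.

**Proposition 9.** *Let $H$ be of the form (1) or (3). Let $a,\ell,N$ be positive integers with $r=a\ell$, $N\ge\max(r^d,3)$ and $\ell\ge C\log N$. Let $v$ be as in Proposition 8, and put*

$$
R_0=Ca(\ell+vt),\qquad\eta=\sup_{x\in\Lambda,\ \psi\in\mathcal T}\|\mathbf 1[\mathcal N_x>N]\psi\|_2 .
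$$

*Suppose that all couplings touching $X[R_0]$ have length at most $a$. Then there is an operator $\tilde A$, determined by $A$, $H_{X[R_0]}$ and the parameters, such that*

$$
\|(\tau_t(A)-\tilde A)\rho^{1/2}\|_2\le CR_0^{d+2}(e^{-\ell}+\eta).
$$

*The constants depend only on $d$ and the constants in (4).*

*Proof.* **One time step.** Fix an interval $[s_0,s_1]$ of length $\Delta\le c\ell/v\le \ell$. Fix a set $Y$ with $Y[a(\ell+2)]\subset X[R_0]$. Write

$$
H=H'+\sum_{x\in Y}Z_x,\qquad H'=H_Y+H_{Y^c},
$$

where $Z_x$ collects the couplings from $x$ to $Y^c$. Let $U'$ be the evolution of $H'$, and let $U'_x$ be that of its restriction to $B_{a(\ell+1)}(x)$.

The unitary $W(s)=U'(s_0,s)U(s,s_0)$ is generated by $\sum_xU'(s_0,s)Z_x(s)U'(s,s_0)$. Let $\tilde W(s)$ be generated by $\sum_xU_x'(s_0,s)Z_x(s)U_x'(s,s_0)$, with $\tilde W(s_0)=1$. Put

$$
\tilde U_Y=U'(s_1,s_0)\tilde W(s_1).
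$$

If $B$ is supported in $Y$, then $\tilde U_Y^*B\tilde U_Y$ is supported in $Y[a(\ell+1)]$ and depends only on the couplings there.

Let $\Pi=\prod_{x\in Y}\mathbf 1[\mathcal N_x\le N]$. We claim that

$$
\|(U(s_1,s_0)-\tilde U_Y)\Pi\|\le C|Y|\Delta^2e^{-\ell}. \tag{8}
$$

Apply Duhamel's formula first to $W-\tilde W$ and then to the difference of their generators. This bounds the left side of (8) by

$$
\sum_{x\in Y}\int_{s_0}^{s_1}ds\int_{s_0}^sdu\;\|K\,G\,\Pi\|,
$$

where

$$
K=\big[H'(u)-H'_{B_{a(\ell+1)}(x)}(u),\;U_x'(u,s)Z_x(s)U_x'(s,u)\big],\qquad G=U'(u,s)U(s,s_0).
$$

This $K$ is the operator $K_\ell$ of Section 3 for $H'$, with time origin $s$ and

$$
\Omega=B_{a(\ell+2)}(x),\qquad h(y)=\lceil|y-x|/a\rceil-1,\qquad O=Z_x(s).
$$

It is supported in $\Omega$ and commutes with $n_\Omega$. We split according to whether $n_\Omega\le C_1N$, for a large integer constant $C_1$.

On $n_\Omega\le C_1N$, apply Proposition 8 with $C_1N$ in place of $N$. This changes $v$ by a bounded factor and gives $\|K\|\le CN^2e^{-2\ell}\le e^{-\ell}$.

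On $n_\Omega=n$ we always have $\|K\|\le8n^4$. Also $\mathcal N_x\ge4^{-d-1}n_\Omega$, and (4) gives $\|e^{c\mathcal N_x}G\Pi\|\le Ce^N$. Hence, for large $C_1$,

$$
\|K\mathbf 1[n_\Omega>C_1N]G\Pi\|\le Ce^N\sup_{n>C_1N}n^4e^{-c'n}\le e^{-N}\le e^{-\ell}.
$$

This proves (8).

**Concatenation.** Divide $[0,t]$ into $m=\lceil vt/(c\ell)\rceil$ equal intervals, numbered backward in time. Then $U(t,0)=U_{(1)}\cdots U_{(m)}$. On interval $j$ use the construction above with $Y=X[(j-1)a(\ell+1)]$, and call the result $\tilde U_{(j)}$. The constant in $R_0$ is chosen so that $R_0\ge ma(\ell+2)$.

Put $\tilde U=\tilde U_{(1)}\cdots\tilde U_{(m)}$ and $\tilde A=\tilde U^*A\tilde U$. Then $\tilde A$ depends only on $A$ and $H_{X[R_0]}$. In the telescoping sum

$$
U-\tilde U=\sum_j\tilde U_{(1)}\cdots\tilde U_{(j-1)}\big(U_{(j)}-\tilde U_{(j)}\big)U_{(j+1)}\cdots U_{(m)},
$$

applied to either vector in (7), each difference acts on some $\psi\in\mathcal T$. Since $\|(1-\Pi)\psi\|_2\le|Y|\eta$, each term is at most $C|Y|(\ell^2e^{-\ell}+\eta)$ by (8). Finally, $|Y|\le CR_0^d$ (with $C$ depending also on $\operatorname{diam}X$) and $m\ell^2\le R_0^2$. $\square$

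For $R\ge R_0$, the Hamiltonians $H$ and $H_{X[R]}$ produce the same $\tilde A$. The bounds on $\eta$ below hold for both. (In case (3), we keep the on-site terms outside $X[R]$, which does not change $\tau_t^{X[R]}(A)$.) Hence

$$
\mathcal E(t,R)\le CR_0^{d+2}(e^{-\ell}+\eta)\qquad\text{for all }R\ge R_0. \tag{9}
$$

## 5. Proofs of Theorems 1 and 4

**Proof of Theorem 1.** Let $a$ be the range. Take $\ell=\lceil t+u\rceil$ and $N=\lceil r^du\rceil$. If $u\ge C\log(2t)$ with $C$ large, then $\log N$ is a small fraction of $u$. So Proposition 9 applies.

Since $t\le r$, (4) gives $\eta\le Ce^{-cu}$. By (5), $v\le Cu\ell^{(d-1)/2}$, and so

$$
R_0\le Ctu(t+u)^{(d-1)/2}.
$$

The polynomial prefactor in (9) is absorbed by decreasing $c$. $\square$

**Proof of Theorem 4.** Since $\mathcal E\le2$, we may assume that $t$ is large. Take

$$
\delta=\varepsilon/(d+2),\qquad a=\lceil t^\delta\rceil,\qquad\ell=\lceil t\rceil,\qquad N=ar^d .
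$$

Then $v\le Ca^{d+1}t^{(d-1)/2}$ and $R_0\le Ct^{(d+1)/2+\varepsilon}$.

Form $H^\flat$ by deleting all couplings longer than $a$ that touch $X[R_0]$. As $\alpha>2d+1$, the constants in (4) are independent of $a$. So Proposition 9 applies to $H^\flat$ with $\eta\le Ce^{-ca}$, and its error is $O(1/t)$.

By (4) with $r=t$, we have $\|(1+n_x)^2\psi\|_2\le Ct^{2d}$ for all $x$ and all $\psi\in\mathcal T$. By (7) and Duhamel's formula, replacing $H$ by $H^\flat$ costs at most

$$
2t\sup_{s,\ \psi\in\mathcal T}\|(H-H^\flat)(s)\psi\|_2\le Ct\,R_0^d\,a^{d-\alpha}\,t^{2d}\le Ct^{5d^2-\delta(\alpha-d)}\le C/t .
$$

The same argument applies to $H_{X[R]}$, with the same $\tilde A$. $\square$

## 6. Proof of Theorem 3

A boson that hops between very differently occupied sites changes the interaction energy by a large amount. Without driving, such hops are off-resonant. We exploit this with a modified energy, a device familiar from dispersive equations (see, for example, [14]). Here the correction is an exact polynomial, so no small divisors arise.

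Put $\mu_q(\psi)=\sup_x\langle\psi,(1+n_x)^q\psi\rangle$.

**Lemma 10.** *Let $H$ be as in (3), and let $q=m(p-1)+1$ with $m\ge2$ even. For $T\ge1$, $|s|\le T$ and $\|\psi\|\le1$,*

$$
\mu_q(e^{-isH}\psi)\le C_qT^d\big(\mu_q(\psi)+T^{q/(p-1)}\big).
$$

*Proof.* Write $H=H_{\rm hop}+H_{\rm int}$ and $\pi(n)=P(n+1)-P(n)$. Choose a polynomial $f$ with $f(n+1)-f(n)=\pi(n)^m$. It has degree $q$ and leading coefficient $c_f>0$. Let

$$
g(n,n')=\sum_{i=0}^{m-1}\pi(n)^i\pi(n')^{m-1-i}.
$$

This symmetric polynomial has degree $q-p$ and satisfies

$$
(\pi(n)-\pi(n'))\,g(n,n')=\pi(n)^m-\pi(n')^m .
$$

Fix $x_0$ and put $w_x=e^{-|x-x_0|/T}$. Define the self-adjoint operator $F=F_0+F_1$, where

$$
F_0=\sum_xw_xf(n_x),\qquad F_1=\sum_{x\ne y}\frac{w_x+w_y}{2}J_{xy}\,b_x^*\,g(n_x,n_y)\,b_y .
$$

The commutation relations give

$$
\begin{aligned}
[H_{\rm hop},F_0]&=-\sum_{x\ne y}J_{xy}\,b_x^*\big(w_x\pi(n_x)^m-w_y\pi(n_y)^m\big)b_y,\\
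[H_{\rm int},F_1]&=\sum_{x\ne y}\frac{w_x+w_y}{2}J_{xy}\,b_x^*\big(\pi(n_x)^m-\pi(n_y)^m\big)b_y .
\end{aligned}
$$

Since $[H_{\rm int},F_0]=0$, we obtain

$$
[H,F]=-\sum_{x\ne y}\frac{w_x-w_y}{2}J_{xy}\,b_x^*\big(\pi(n_x)^m+\pi(n_y)^m\big)b_y+[H_{\rm hop},F_1]. \tag{10}
$$

Let $I_j=\sum_xw_x\langle(1+n_x)^j\rangle$, with expectations in the evolving vector. A number-conserving product of at most $2j$ ladder operators on a set $Z$ has expectation bounded by $C_j\langle(1+n_Z)^j\rangle$. Weights at bounded distance are comparable, and $|w_x-w_y|\le Cw_x/T$ across a bond.

So the sum in (10) has expectation at most $CI_q/T$ in absolute value. The monomials in $F_1$ have at most $2(q-p+1)$ factors, and commutation with the quadratic operator $H_{\rm hop}$ does not increase this number. Thus

$$
\Big|\frac d{ds}\langle F\rangle\Big|\le C\big(I_q/T+I_{q-p+1}\big),\qquad|\langle F\rangle-c_fI_q|\le CI_{q-1}.
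$$

The second bound implies $cI_q-CI_0\le\langle F\rangle\le CI_q$. Splitting according to whether $(1+n_x)^{p-1}\ge T$ gives

$$
I_{q-p+1}\le\big(I_q+T^{q/(p-1)}I_0\big)/T .
$$

Since $I_0$ is constant, Grönwall's inequality applied to $\langle F\rangle+CT^{q/(p-1)}I_0$ yields

$$
I_q(s)\le C\big(I_q(0)+T^{q/(p-1)}I_0\big)\qquad(|s|\le T).
$$

The lemma follows because $w_{x_0}=1$ and $\sum_xw_x\le CT^d$. $\square$

**Proof of Theorem 3.** For (a), Lemma 10 and Markov's inequality bound the probability by $C_qt^{d-q\varepsilon}$, and $q$ may be arbitrarily large.

For (b), we may assume that $R$ is large. Put $T=R^{1/(\beta+\varepsilon)}\ge t$. The decomposition $A=\sum_jA_j$ from Section 2 and the inequality $n_x\le n_{X\cup\{x\}}$ give $\mu_q(A\psi)\le C_q\mu_q(\psi)$. Two applications of Lemma 10 then show that

$$
\mu_q(\psi)\le C_qT^{2d+q/(p-1)}\qquad(\psi\in\mathcal T).
$$

Let $a$ be the range, and take

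$$
\delta=\varepsilon/(d+2),\qquad\ell=\lceil T^\delta\rceil,\qquad N=\lceil r^dT^{1/(p-1)+\delta}\rceil .
$$

By convexity, $\langle\psi,\mathcal N_x^q\psi\rangle\le(Cr^d)^q\mu_q(\psi)$. Hence $\eta^2\le C_qT^{2d-q\delta}$.

If $p=2$, then $H$ has the form (1) after rescaling time, and (5) gives $v\le C\sqrt N$. If $p\ge3$, we use $v=N$. In both cases

$$
R_0\le CT^{\beta+(d+1)\delta}\le R .
$$

Now apply (9) with $q$ large. $\square$

## 7. Proof of Theorem 2

The protocol first gathers bosons on a line, as in [1]. It then relays one bit along the line by alternating on-site interaction with weak hopping. The interaction converts an excess of particles into a phase. The hopping converts that phase into an excess of particles on the next site. The resulting map is $\xi\mapsto\sin(\pi\xi/2)$, whose stable fixed points $\pm1$ correct the noise.

We write $|z\rangle$ for the coherent state of amplitude $z$.

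### Parameters

Let $m=\lfloor t/(\pi d)\rfloor$, $\nu=m^{d-1}$ and $L=C_1\sqrt{\log t}$, where $C_1$ is a large constant. Define $\sigma\in(0,\pi/2)$ by $\sin\sigma=L/\sqrt\nu$. Let $\kappa$ be the element of $(2\pi/\nu)\mathbb Z$ nearest to $\pi/(4L\sqrt\nu)$. Put

$$
R=\lfloor t\sqrt\nu/(4L)\rfloor,\qquad\Lambda=\{0,\dots,R\}\times\{0,\dots,m-1\}^{d-1}.
$$

Then $R\ge ct^{(d+1)/2}/\sqrt{\log t}$. The state $\psi_\pm$ has amplitude $\mp i$ at the sites with $x_1=0$, and amplitude $1$ elsewhere.

### Stage 1: concentration

The hopping term $\pm i(b_x^*b_y-b_y^*b_x)$ rotates a pair of coherent amplitudes by a real rotation. If the two amplitudes have equal phases, it merges them onto one site in time at most $\pi/2$, preserving that phase.

We merge along all rows in direction $2$ in parallel, then in direction $3$, and so on. This takes time at most $(d-1)m\pi/2\le t/2$.

Call the site $je_1$ *mode $j$*. Mode $0$ is now exactly in the state $|\mp i\sqrt\nu\rangle$. Modes $1,\dots,R$ are each in the state $|\sqrt\nu\rangle$.

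### Stage 2: relay

For $1\le j<R$, step $j$ applies $\frac12n_j^2$ for time $\kappa$, and then $-(b_j^*b_{j+1}+b_{j+1}^*b_j)$ for time $\sigma$. Call the resulting unitary $G_j$. Step $0$ consists of the hopping pulse alone.

Each step takes time at most $2L/\sqrt\nu$, so the relay takes at most $t/2$. We set $H=0$ for the remaining time.

The hopping pulse maps $|z\rangle|\sqrt\nu\rangle$ to a product of coherent states. The amplitude of the second one is

$$
\sqrt\nu\cos\sigma+iz\sin\sigma. \tag{11}
$$

Fix the sign $\pm$ and define

$$
S=\big\{\sqrt\nu\cos\sigma+L(\xi+i\zeta):\ |\xi\mp1|\le\tfrac14,\ |\zeta|\le2\big\},\qquad Q_j=\frac1\pi\int_S|z\rangle\langle z|_j\,d^2z .
$$

Then $0\le Q_j\le1$, and $S$ has area $2L^2$. If $S$ contains the disc of radius $L/10$ around $z$, then

$$
\|(1-Q_j)|z\rangle\|^2\le\langle z|(1-Q_j)|z\rangle\le e^{-L^2/100}. \tag{12}
$$

After step $0$, mode $1$ is in the coherent state at the centre of $S$.

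### The interaction pulse

We claim that for $z\in S$ and every $M$,

$$
e^{-i\kappa n^2/2}|z\rangle=\int_{|\vartheta|\le1/10}g_z(\vartheta)\,\big|ze^{-i(\kappa|z|^2+\vartheta)}\big\rangle\,d\vartheta+O\big(\kappa^M+e^{-cL^2}\big), \tag{13}
$$

where $|g_z|\le\kappa^{-1/2}$ and the error is in norm.

Put $y=n-|z|^2$. Up to a scalar phase, the left side of (13) equals $e^{-i\kappa y^2/2}|ze^{-i\kappa|z|^2}\rangle$. Choose a smooth $\chi$ with values in $[0,1]$, supported in $[-\frac1{10},\frac1{10}]$ and equal to one on $[-\frac1{20},\frac1{20}]$. Completing the square gives

$$
(2\pi i\kappa)^{-1/2}\int\chi(\vartheta)\,e^{i\vartheta^2/(2\kappa)-i\vartheta y}\,d\vartheta=e^{-i\kappa y^2/2}\,\big(e^{i\kappa\partial^2/2}\chi\big)(\kappa y).
$$

Taylor expansion of the Fourier multiplier $e^{i\kappa\partial^2/2}$ shows that the last factor is uniformly bounded, and that it equals $1+O(\kappa^M)$ for $|\kappa y|<\frac1{20}$.

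In our coherent state, $y$ is a centred Poisson variable of variance $|z|^2\sim\nu$. Since $1/\kappa\asymp L\sqrt\nu$, the event $|\kappa y|\ge\frac1{20}$ has probability at most $2e^{-cL^2}$. Finally, $e^{-i\vartheta y}$ multiplies a coherent amplitude by $e^{-i\vartheta}$, up to a scalar phase. This proves (13).

### Stability

Let $z\in S$ have coordinates $(\xi,\zeta)$. Then $|z|^2=\nu+2L\sqrt\nu\,\xi+O(L^2)$. Since $\kappa\nu\in2\pi\mathbb Z$,

$$
\kappa|z|^2\equiv\tfrac\pi2\xi+o(1)\pmod{2\pi},
$$

uniformly on $S$ as $t\to\infty$. By (11), each coherent state in the integral (13) produces on the next mode an amplitude with coordinates

$$
\xi'=\sin\big(\tfrac\pi2\xi+\vartheta\big)+o(1),\qquad|\zeta'|\le1+o(1).
$$

Here

$$
1\ge\pm\sin\big(\tfrac\pi2\xi+\vartheta\big)\ge\cos\big(\tfrac\pi8+\tfrac1{10}\big)>0.88 .
$$

So for large $t$, the disc of radius $L/10$ around the new amplitude lies in $S$. Combining (12) and (13),

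$$
\sup_{z\in S}\big\|(1-Q_{j+1})G_j|z\rangle|\sqrt\nu\rangle\big\|\le\delta:=C_M\big(\kappa^M+\kappa^{-1/2}e^{-cL^2}\big).
$$

Let $\Psi_j$ be the full state just before step $j$. In it, mode $j+1$ is still unentangled and in the state $|\sqrt\nu\rangle$. Write $\Psi_j=(1-Q_j)\Psi_j+Q_j\Psi_j$, and insert the integral defining $Q_j$ in the second term. This gives

$$
\|(1-Q_{j+1})\Psi_{j+1}\|\le\|(1-Q_j)\Psi_j\|+L^2\delta .
$$

Starting from (12) for mode $1$, the final state satisfies $\|(1-Q_R)\Psi_R\|\le RL^2\delta$.

### Readout

Take $A=\operatorname{sgn}(n_{Re_1}-\nu)$. For $z\in S$ we have $\pm(|z|^2-\nu)\ge L\sqrt\nu$. By the Poisson tail bound, $\|\mathbf 1[A\ne\pm1]\,|z\rangle\|\le Ce^{-cL^2}$. Therefore

$$
\|\mathbf 1[A\ne\pm1]\Psi_R\|\le RL^2\delta+CL^2e^{-cL^2}.
$$

The quantities $R$ and $1/\kappa$ are polynomially bounded in $t$, and $\kappa\le Ct^{-1/2}$. Choosing $M$ and $C_1$ large makes the right side $o(1/t)$. This proves Theorem 2. $\square$

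## 8. What remains open

Theorems 1 and 2 determine the exponent but leave a factor $(\log t)^{3/2}$. The protocol starts from coherent states, and we have not shown that a Mott state attains the same exponent.

We do not claim that Theorem 3 is sharp. Whether the time-independent model has a linear light cone (Question 1 of [5]) remains open. The exact two-body exponent at a fixed finite $\alpha$ is also not determined here.
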